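\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The least complexity of aperiodic Wang tilings in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every tiling by an aperiodic set of Wang cubes contains at least
$\lfloor \ell/104\rfloor\lfloor m/104\rfloor\lfloor n/104\rfloor$ patterns of
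shape $\ell\times m\times n$. More generally, a Delone set of $\R^d$, $d\geq3$,
whose nonperiodicity is forced by local rules has at least $cT^3$ patches of
radius $T$. Thus a conjecture of Lagarias and Pleasants, which is false in
general, holds in three-dimensional space in the presence of local rules. This
does not extend to higher dimensions: for every $d\geq3$ we construct an
aperiodic set of $d$-dimensional Wang tiles with a tiling of complexity
$n^{3+o(1)}$. The least complexity exponent of an aperiodic Wang tiling of
$\Z^d$ is therefore $\min(d,3)$. The lower bound follows from a structure
theorem for sets that have $d-2$ short independent periods on every large ball.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Wang tile} of dimension $d$ is a unit cube of $\R^d$ with a color on each
facet. For $d=3$ it is called a \emph{Wang cube}. A \emph{tiling} by a finite set
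$\T$ of Wang tiles is a map $x:\Z^d\to\T$ such that adjacent tiles give the same
color to their common facet. These tilings form the \emph{Wang shift}
$\Omega_\T$. We call $\T$ \emph{aperiodic} if $\Omega_\T\neq\varnothing$ and no
tiling is invariant under a nonzero translation. This is often called strong
aperiodicity, and sets of Wang cubes with this property are known \cite{CuK95}.
The \emph{complexity} $P_x(n_1,\dots,n_d)$ is the number of distinct patterns of
shape $n_1\times\dots\times n_d$ in $x$, and $P_x(n)=P_x(n,\dots,n)$.

How simple can a tiling by an aperiodic set be? If simplicity is measured by the
number of tiles, the answer in the plane is 11 \cite{JR21}. The growth of $P_x$
is a measure which does not depend on the way the tiling is encoded. Labb\'e's
article on a self-similar set of 19 Wang tiles \cite{Lab19} ends with the
observation that its complexity is quadratic, and that linearly repetitive tilings
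of dimension $d$, which include the primitive self-similar ones, have complexity
$O(n^d)$. We ask whether an aperiodic tile set can do better.

In the plane it cannot, by the work on Nivat's conjecture listed in
Table~\ref{tab:bounds}. Lagarias and Pleasants \cite[Conjecture 1.1]{LP03}
conjectured that the same holds in every dimension: the number $N(T)$ of patches
of radius $T$ in a nonperiodic Delone set of $\R^d$ should satisfy
$\limsup N(T)/T^d>0$. This is known for linearly repetitive sets \cite{Len04} and
for Meyer sets without annihilators \cite{HK25}. In general, the planar theory
breaks down in dimension three. Sander and Tijdeman \cite{ST00} noticed that two
skew lines at distance $n$ in a constant background give only $O(n^2)$ patterns
of size $n$. Iterating this example gives a repetitive nonperiodic set with
$N(T)=O(T^2\log T)$ along a sequence of radii \cite[proof of Theorem 2.2]{LP03}.
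The conjecture itself was disproved by Cassaigne, see \cite[Sec.~6.2]{HK25}.

\begin{table}[h]
\begin{center}\small
\begin{tabular}{lclll}
Authors & $d$ & Hypothesis on $x$ & Lower bound & Reference\\ \hline
Morse, Hedlund & 1 & nonperiodic & $P_x(n)>n$ & \cite{MH38}\\
Epifanio et al. & 2 & nonperiodic & $P_x(m,n)\geq mn/144$ & \cite{EKM03}\\
Quas, Zamboni & 2 & nonperiodic & $P_x(m,n)>mn/16$ & \cite{QZ04}\\
Cyr, Kra & 2 & nonperiodic & $P_x(m,n)>mn/2$ & \cite{CK15}\\
Kari, Szabados & 2 & nonperiodic & $P_x(n)>n^2$ for large $n$ & \cite{KS20}\\
Kari, Moutot & 2 & tiling by an aperiodic set & $P_x(m,n)>mn$ & \cite{KM23}\\
Lenz & any & nonperiodic, linearly repetitive & $P_x(n)\geq c_xn^d$ & \cite{Len04}\\
\end{tabular}
\end{center}
\caption{Some earlier lower bounds on the complexity.}
\label{tab:bounds}
\end{table}

Our main result is that no counterexample can be enforced by Wang cubes. The
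bound holds for every box, with a constant that does not depend on the tile set.

\begin{theorem}\label{thm:main}
Let $\T$ be an aperiodic set of Wang cubes. For every $x\in\Omega_\T$ and all
$n_1,n_2,n_3\geq1$,
\[
P_x(n_1,n_2,n_3)\geq
\Big\lfloor\frac{n_1}{104}\Big\rfloor
\Big\lfloor\frac{n_2}{104}\Big\rfloor
\Big\lfloor\frac{n_3}{104}\Big\rfloor .
\]
\end{theorem}

The proof does not need a lattice. It applies to Delone sets, which are the
setting of \cite{LP03}, and hence to every tiling of finite local complexity by
an aperiodic set of polyhedra. The terms used in the next statement are defined
in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:delone}
Let $d\geq3$ and let $x$ be a colored Delone set of $\R^d$ with finite local
complexity and with aperiodic local rules of radius $r$. Then
\[
N_x(T)\geq\Big(\frac{T}{240\,d\,r}\Big)^3\qquad\text{for every } T>0 .
\]
If $d\geq4$, then moreover $N_x(T)/T^3\to\infty$.
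\end{theorem}

One might expect the exponent $d$ in Theorem~\ref{thm:delone}. In fact the
exponent 3 is optimal.

\begin{theorem}\label{thm:example}
For every $d\geq3$, there exist an aperiodic set $\T_d$ of Wang tiles of
dimension $d$, a tiling $x\in\Omega_{\T_d}$ and a constant $C$ such that
$P_x(n)\leq n^3e^{C\sqrt{\log n}}$ for every $n\geq2$.
\end{theorem}

So, under aperiodic local rules, the conjecture of Lagarias and Pleasants is true
for $d=3$ and false for every $d\geq4$. With the planar results
\cite{EKM03,Lab19}, we obtain the least exponent in all dimensions.

\begin{corollary}\label{cor:exponent}
Let $d\geq2$. The minimum of $\liminf_{n}\log P_x(n)/\log n$, over all tilings
$x$ by aperiodic sets of Wang tiles of dimension $d$, is $\min(d,3)$. The same
holds for $\limsup$.
\end{corollary}

The proof of the lower bounds starts as in \cite{EKM03,QZ04}: few patterns give
short periods on every large ball, and an argument of Fine and Wilf type
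\cite{FW65} propagates them. In the plane, two directions of propagation must
cross, which forces a global period. In space they can avoid each other, as skew
lines do. Our key result, Theorem~\ref{thm:structure}, says that they can do so
only in the presence of a fully periodic ball or of infinitely many periodic
slabs. In both cases we cut and paste to get a periodic tiling that obeys the
same local rules.

The tile set $\T_d$ is built on Robinson's tiles \cite{Rob71}. Each of the $d-2$
additional coordinates is made nonperiodic by its own family of Robinson squares.
The families are arranged so that a window of size $n$ sees long periods in at
most one of these coordinates.

Section~\ref{sec:prelim} contains the definitions and two lemmas on local periods.
Section~\ref{sec:sufficient} proves the structure theorem.
Theorems~\ref{thm:main} and~\ref{thm:delone} are deduced from it in
Section~\ref{sec:lower}, and Theorem~\ref{thm:example} is proved in
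Section~\ref{sec:example}.

\section{Preliminaries}\label{sec:prelim}

We write $B(p,R)$ for the closed Euclidean ball of center $p$ and radius $R$. A
\emph{lattice} is a discrete subgroup of $\R^d$, of any rank. If $\Lambda$ is a
lattice, $\Q\Lambda$ and $\R\Lambda$ are its rational and real spans. A function on
$\R^d$ is \emph{periodic} if it is invariant under some nonzero translation.

\subsection{Colored Delone sets}

Let $\A$ be a finite set with $0\notin\A$. A \emph{colored Delone set} is a
function $x:\R^d\to\A\cup\{0\}$ whose support $\supp x=\{z\mid x(z)\neq0\}$ is
uniformly discrete and meets every ball of some fixed radius. The \emph{patch} of
radius $T$ at $a\in\supp x$ is the function $z\mapsto x(a+z)$ on $B(0,T)$. We let
$N_x(T)$ be the number of distinct patches of radius $T$. We say that $x$ has
\emph{finite local complexity} (FLC) if $N_x(T)$ is finite for every $T$. Then
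each ball contains only finitely many differences of two points of $\supp x$.

A function on a ball \emph{occurs} in $x$ if it is a translate of a restriction of
$x$. The \emph{hull} of $x$ is the set of functions $y:\R^d\to\A\cup\{0\}$ whose
restriction to every ball occurs in $x$. We say that $x$ is \emph{repetitive} if
its restriction to any given ball occurs inside every sufficiently large ball. We
use two standard facts about a colored Delone set $x$ with FLC, see
\cite[Sec.~3]{LP03} and \cite[Ch.~5]{BG13}.
\begin{enumerate}[(H1)]
\item Every sequence of translates $x(a_j+\cdot)$ with $a_j\in\supp x$ has a
subsequence which is eventually constant on each ball. Its limit is in the hull.
\item The hull contains a repetitive colored Delone set.
\end{enumerate}

\subsection{Local rules}

\begin{definition}
Let $x$ be a colored Delone set. A function $y:\R^d\to\A\cup\{0\}$ is
\emph{$r$-legal} for $x$ if its restriction to every ball of radius $r$ occurs in
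$x$. We say that $x$ has \emph{aperiodic local rules of radius $r$} if $\supp x$
meets every ball of radius $r$ and no $r$-legal function is periodic.
\end{definition}

If this holds for $r$, it holds for every larger radius. We do not require the
legal functions to lie in the hull of $x$.

\begin{lemma}\label{lem:wang}
Let $x$ be a tiling by an aperiodic set of Wang tiles. Let
$\varepsilon_1,\dots,\varepsilon_d>0$ and $r^2\geq\sum\varepsilon_i^2$. Put the
color $x(k)$ at the point $(\varepsilon_1k_1,\dots,\varepsilon_dk_d)$ for every
$k\in\Z^d$. The resulting colored Delone set has FLC and aperiodic local rules of
radius $r$.
\end{lemma}

\begin{proof}
The support is the lattice $L=\prod\varepsilon_i\Z$, which meets every ball of
radius $r$. Let $y$ be $r$-legal. For every $q\in\supp y$, the support of $y$
coincides with $q+L$ on $B(q,r)$, and the tile at $q$ matches its $2d$ neighbors.
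Take $p\in\supp y$. It follows that $p+L\subset\supp y$, and equality holds since
the balls $B(q,r)$ with $q\in p+L$ cover $\R^d$. So $y$ is a tiling placed on
$p+L$, and a period of $y$ would be a period of this tiling.
\end{proof}

\subsection{Local periods}

Fix $\rho>0$ and put $K=d\rho$. A vector is \emph{short} if its length is at most
$\rho$. A lattice is \emph{short} if it is generated by linearly independent short
vectors. If $\Lambda$ is short, every point of $\R\Lambda$ is within distance $K$
of $\Lambda$. Hence
\begin{equation}\label{eq:orbit}
\text{every $\Lambda$-orbit in } B(q,s)+\R\Lambda \text{ meets } B(q,s+K).
\end{equation}

A vector $v$ is a \emph{period of $x$ on a ball $B$} if $x(z+v)=x(z)$ whenever $z$
and $z+v$ are both in $B$. We let
\[
W(p,R)=\text{the real span of the short periods of $x$ on } B(p,R).
\]
This space depends only on the restriction of $x$ to $B(p,R)$, up to translation.
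Moreover,
\begin{equation}\label{eq:monotone}
B(p',R')\subset B(p,R)\quad\Longrightarrow\quad W(p,R)\subset W(p',R').
\end{equation}

\begin{lemma}\label{lem:model}
Let $x$ be a colored Delone set, $p\in\R^d$ and $R>K$. There exist a short lattice
$\Lambda$ with $\R\Lambda=W(p,R)$, generated by short periods of $x$ on $B(p,R)$,
and a $\Lambda$-invariant function $f:\R^d\to\A\cup\{0\}$ with locally finite
support such that $f=x$ on $B(p,R-K)$.
\end{lemma}

We call $f$ a \emph{model} of $x$ on $B(p,R)$, with lattice $\Lambda$.

\begin{proof}
Let $v_1,\dots,v_k$ be a basis of $W(p,R)$ made of short periods, and let
$\Lambda$ be the lattice that they generate. Let $z,z'\in B(p,R-K)$ with
$z'-z=\sum n_iv_i\in\Lambda$. Follow the point
$z+\sum\lfloor\theta n_i\rfloor v_i$ as $\theta$ goes from 0 to 1, changing one
coefficient at a time. This gives a path from $z$ to $z'$ with steps $\pm v_i$.
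It stays within distance $K$ of the segment $[z,z']$, hence in $B(p,R)$. So
$x(z)=x(z')$. On each $\Lambda$-orbit that meets $B(p,R-K)$, let $f$ be this
common value of $x$. On the other orbits let $f=0$. The support of $f$ is a finite
union of orbits.
\end{proof}

The next lemma is a variant of the theorem of Fine and Wilf.

\begin{lemma}\label{lem:finewilf}
Let $f,f':\R^d\to\A\cup\{0\}$ be invariant under short lattices $\Lambda,\Lambda'$
respectively, with $\R\Lambda\subset\R\Lambda'$. Suppose that $f=f'$ on
$B(q,s+2K)$.
\begin{enumerate}[\rm (i)]
\item We have $f=f'$ on $B(q,s)+\R\Lambda$.
\item If $\supp f'$ is locally finite and meets $B(q,s)$, then
$\Q\Lambda=\Q\Lambda'\cap\R\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ be a short generator of $\Lambda$ and $z\in B(q,s)+\R\Lambda'$. By
\eqref{eq:orbit}, there is $z'\in(z+\Lambda')\cap B(q,s+K)$. Both $z'$ and $z'+v$
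are in $B(q,s+2K)$, so
\[
f'(z+v)=f'(z'+v)=f(z'+v)=f(z')=f'(z')=f'(z).
\]
Thus $f'$ is $\Lambda$-invariant on $B(q,s)+\R\Lambda'$. In particular $f$ and $f'$
are both $\Lambda$-invariant on $B(q,s)+\R\Lambda$, and (i) follows from
\eqref{eq:orbit}.

For (ii), take $a\in\supp f'\cap B(q,s)$. Then
$a+\Lambda+\Lambda'\subset\supp f'$, so $\Lambda+\Lambda'$ is a discrete subgroup
of $\R\Lambda'$. It therefore contains $\Lambda'$ with finite index, and
$\Q\Lambda\subset\Q\Lambda'\cap\R\Lambda$. Rationally independent vectors of
$\Q\Lambda'$ are independent over $\R$, so the right-hand side has dimension at
most the rank of $\Lambda$.
\end{proof}

\section{A sufficient condition for periodicity}\label{sec:sufficient}

In this section we describe the sets that have $d-2$ independent local periods
everywhere. We then show that their local rules always allow a periodic set.

\begin{theorem}\label{thm:structure}
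Let $d\geq3$, $\rho>0$ and $K=d\rho$. Let $x$ be a repetitive colored Delone set
of $\R^d$ with FLC whose support meets every ball of radius $\rho$. Suppose that
\begin{equation}\label{eq:hyp}
\dim W(p,9K)\geq d-2\qquad\text{for every } p\in\R^d.
\end{equation}
Then at least one of the following holds:
\begin{enumerate}[\rm (i)]
\item $x$ is invariant under a lattice of rank $d-2$;
\item $W(p,3K)=\R^d$ for some $p\in\R^d$;
\item there is a short lattice $\Lambda$ of rank $d-1$ such that $x$ is
$\Lambda$-invariant on the slab $B(p,2\rho)+\R\Lambda$ for points $p$ arbitrarily
far from the hyperplane $\R\Lambda$.
\end{enumerate}
\end{theorem}

Until the end of the proof, we assume that (ii) fails. Put $W(p)=W(p,4K)$. By
\eqref{eq:monotone},
\[
W(p,9K)\subset W(p)\subset W(p,3K),
\]
and these three spaces have dimension $d-2$ or $d-1$. We call $p$ \emph{singular}
if $\dim W(p)=d-2$, and \emph{regular} otherwise. If $p$ is singular, we call the
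affine subspace $p+W(p)$ a \emph{singular flat}. When $d=3$, it is a line. We say
that two points are \emph{close} if their distance is at most $\rho$.

\subsection{Singular flats}

The periods at a singular point extend along the whole flat, and no new period
appears on the way.

\begin{lemma}\label{lem:flat}
Let $p$ be singular and $V=W(p)$. Then $W(q,9K)=W(q,5K)=V$ for every $q\in p+V$.
\end{lemma}

\begin{proof}
For each $q$, let $F_q$ be a model of $x$ on $B(q,9K)$, so that $F_q=x$ on
$B(q,8K)$. Put $s=5K+\rho$ and $Z=B(p,s)+V$. Say that $q\in p+V$ is \emph{good} if
$W(q,9K)=W(q,5K)=V$ and $F_q=F_p$ on $Z$. The point $p$ is good by
\eqref{eq:monotone} and \eqref{eq:hyp}. It suffices to show that a point
$q'\in p+V$ which is close to a good point $q$ is good.

We have $B(q',5K)\subset B(q,s)\subset Z$, so $x=F_q=F_p$ on $B(q',5K)$. The
lattice of $F_p$ is short and spans $V$, so it contains a vector $\lambda$ with
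$|p+\lambda-q'|\leq K$. Then $B(p+\lambda,4K)\subset B(q',5K)$, and for
$z\in B(p,4K)$ we get
\[
x(z+\lambda)=F_p(z+\lambda)=F_p(z)=x(z).
\]
Therefore
\[
W(q',9K)\subset W(q',5K)\subset W(p+\lambda,4K)=V,
\]
and these inclusions are equalities by \eqref{eq:hyp}. Finally, $F_q$ and $F_{q'}$
agree with $x$ on $B(q',8K-\rho)$, and $s+2K\leq8K-\rho$.
Lemma~\ref{lem:finewilf} gives $F_{q'}=F_q$ on $B(q',s)+V=Z$.
\end{proof}

\begin{lemma}\label{lem:nested}
Let $q$ and $q'$ be close.
\begin{enumerate}[\rm (i)]
\item If $q$ and $q'$ lie on singular flats, these flats have the same direction.
\item If $q'$ is regular, then $W(q)\subset W(q')$.
\end{enumerate}
In particular, one of the spaces $W(q)$ and $W(q')$ always contains the other.
\end{lemma}

\begin{proof}
(i) Let $V$ and $V'$ be the two directions. By Lemma~\ref{lem:flat} and
\eqref{eq:monotone}, $V=W(q,9K)\subset W(q',5K)=V'$, and both spaces have
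dimension $d-2$.

(ii) We have $W(q)\subset W(q',3K)$ by \eqref{eq:monotone}. The latter space
contains $W(q')$ and has dimension at most $d-1$, so it equals $W(q')$.
\end{proof}

\subsection{Periodic slabs}

For each $p$, fix a model $f_p$ of $x$ on $B(p,4K)$, with lattice $\Lambda_p$.
Thus $\R\Lambda_p=W(p)$ and $f_p=x$ on $B(p,3K)$. A short period on $B(p,4K)$ is a
difference of two points of $\supp x$, because $\supp x$ meets $B(p,\rho)$. By
FLC, \emph{there are only finitely many distinct lattices $\Lambda_p$}.

\begin{lemma}\label{lem:continuation}
Let $U$ be a linear subspace of $\R^d$.
\begin{enumerate}[\rm (i)]
\item If $U\subset W(q)$ for every $q\in p+U$, then $x=f_p$ on $B(p,2\rho)+U$.
\item If $U\subset W(q)$ for every $q\in\R^d$, then $\Q\Lambda_q\cap U$ does not
depend on $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q,q'$ be close points with $U\subset W(q)\cap W(q')$. By
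Lemma~\ref{lem:nested}, we may assume that $W(q)\subset W(q')$. The models $f_q$
and $f_{q'}$ agree with $x$ on $B(q,3K-\rho)$, and $3K-\rho\geq2\rho+2K$ since
$d\geq3$. Lemma~\ref{lem:finewilf} with $s=2\rho$ gives
\[
f_q=f_{q'}\ \text{ on } B(q,2\rho)+U
\qquad\text{and}\qquad
\Q\Lambda_q\cap U=\Q\Lambda_{q'}\cap U .
\]
The second equality proves (ii). Under the hypothesis of (i), the first one shows
that all the models $f_q$ with $q\in p+U$ coincide on $B(p,2\rho)+U$. Each point
of this set lies in a ball $B(q,2\rho)$ with $q\in p+U$, on which $x=f_q$.
\end{proof}

We call $p$ \emph{crystalline} if every point of $p+W(p)$ is regular. In this
case $W$ is constant on the hyperplane $p+W(p)$ by Lemma~\ref{lem:nested}(ii). So
Lemma~\ref{lem:continuation}(i) shows that
\begin{equation}\label{eq:slab}
x \text{ is $\Lambda_p$-invariant on } B(p,2\rho)+W(p)
\text{ if $p$ is crystalline.}
\end{equation}
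The next lemma says that the direction of the singular flats can change only
across crystalline points. It uses the fact that two nonparallel flats of
dimension $d-2$ in a common hyperplane must meet.

\begin{lemma}\label{lem:direction}
Let $B$ be a ball without crystalline points. There is a singular flat whose
direction is contained in $W(p)$ for every $p\in B$.
\end{lemma}

\begin{proof}
Let $p\in B$. We first show that $p+W(p)$ contains a singular flat. This is clear
if $p$ is singular. Otherwise, the hyperplane $p+W(p)$ contains a singular point.
Join $p$ to it by a sequence of points of this hyperplane, each close to the next,
and let $q$ be the first singular point of the sequence. By
Lemma~\ref{lem:nested}(ii), $W$ is equal to $W(p)$ at all the points before $q$,
and $W(q)\subset W(p)$. Thus $q+W(q)\subset p+W(p)$.

Choose such a flat $E_p\subset p+W(p)$ for each $p\in B$. It remains to show that
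$E_p$ and $E_q$ have the same direction when $p,q\in B$ are close. If both points
are singular, this is Lemma~\ref{lem:nested}(i). Otherwise, say that $p$ is
regular, so that $W(q)\subset W(p)$. Then $E_p$ and $E_q+(p-q)$ are affine
subspaces of dimension $d-2$ in the hyperplane $p+W(p)$. If their directions were
different, they would intersect. A point of $E_p$ would then be close to a point
of $E_q$, contrary to Lemma~\ref{lem:nested}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Suppose that (ii) and (iii) both fail. There are finitely many lattices
$\Lambda_p$, so by \eqref{eq:slab} the crystalline points lie within bounded
distance of finitely many hyperplanes. Hence there are arbitrarily large balls
without crystalline points. In particular there is a singular point $p_0$. Put
$V=W(p_0)$.

Let $q\in\R^d$, and take a ball that contains $B(p_0,4K)$ and $B(q,4K)$. By
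repetitivity, the restriction of $x$ to it occurs, translated by some vector $t$,
inside a ball without crystalline points. By Lemma~\ref{lem:direction}, the spaces
$W(p_0+t)=V$ and $W(q+t)=W(q)$ contain a common subspace of dimension $d-2$. So
$V\subset W(q)$ for every $q\in\R^d$.

By Lemma~\ref{lem:continuation}(ii), $\Lambda_{p_0}\subset\Q\Lambda_q$ for every
$q$. As there are finitely many lattices $\Lambda_q$, some integer $M\geq1$
satisfies $M\Lambda_{p_0}\subset\Lambda_q$ for every $q$. By
Lemma~\ref{lem:continuation}(i), $x=f_q$ on $q+V$. Therefore $x(q+w)=x(q)$ for all
$q\in\R^d$ and $w\in M\Lambda_{p_0}$, which is (i).
\end{proof}

\subsection{Cutting and pasting}

\begin{proposition}\label{prop:ball}
Let $d\geq3$ and let $x$ be a colored Delone set of $\R^d$ with FLC and with
aperiodic local rules of radius $r$. For every $\rho\geq r$, there is a ball of
radius $9d\rho$ on which the periods of $x$ of length at most $\rho$ span a space
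of dimension at most $d-3$.
\end{proposition}

\begin{proof}
Otherwise $x$ satisfies \eqref{eq:hyp}. This property and the hypotheses pass to
the hull, so by (H2) we may assume that $x$ is repetitive. We obtain a
contradiction by finding a periodic $\rho$-legal function in each case of
Theorem~\ref{thm:structure}.

In case (i), take $x$ itself. In case (ii), take a model of $x$ on $B(p,3K)$. It
agrees with $x$ on $B(p,2K)$, and its lattice moves every ball of radius $\rho$
into $B(p,K+\rho)\subset B(p,2K)$.

In case (iii), let $h$ be a linear form of norm 1 with kernel $\R\Lambda$. Replace
each point $p$ by a close point $a$ of $\supp x$. Then $x$ is $\Lambda$-invariant
on $B(a,\rho)+\R\Lambda$, and the values $h(a)$ are unbounded. By FLC, two of these
points $a$ and $b$ have the same patch of radius $K+\rho$ and satisfy $h(t)>\rho$,
where $t=b-a$. By \eqref{eq:orbit} and the $\Lambda$-invariance on both slabs,
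\begin{equation}\label{eq:paste}
x(z+t)=x(z)\qquad\text{whenever } |h(z-a)|\leq\rho .
\end{equation}
Let $y$ be the function of period $t$ that agrees with $x$ on
$S=\{z\mid0\leq h(z-a)<h(t)\}$. By \eqref{eq:paste}, $y=x$ at every point within
distance $\rho$ of $S$. Up to a multiple of $t$, every ball has its center in
$S$. So $y$ is $\rho$-legal.
\end{proof}

\section{Lower bounds on the complexity}\label{sec:lower}

We now count the patterns that cover the ball given by
Proposition~\ref{prop:ball}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n_i\geq104$ for each $i$. Place the tiling on the lattice
$L=\prod\frac1{n_i}\Z$ and put $\rho=1/60$. Since $\sqrt3/104<\rho$,
Lemma~\ref{lem:wang} and Proposition~\ref{prop:ball} give a ball $B=B(p,9/20)$ on
which the resulting colored Delone set has no nonzero period of length at most
$\rho$.

The cube $p-(\frac12,\frac12,\frac12)+[0,\frac1{104})^3$ contains at least
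$\prod\lfloor n_i/104\rfloor$ points $a\in L$. For each of them, the cube
$a+[0,1)^3$ contains $B$ and carries a pattern of shape
$n_1\times n_2\times n_3$. If two such points $a\neq b$ gave the same pattern,
then $b-a$ would be a period on $B$ of length less than $\sqrt3/104$. So these
patterns are distinct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:delone}]
We may assume that $T>240dr$. Put $\rho=T/(10d)$, so that $\rho>24r$. By
Proposition~\ref{prop:ball}, there is a point $p$ such that $W=W(p,9d\rho)$ has
dimension at most $d-3$. Let $D=\supp x\cap B(p,\rho/2)$. For $a\in D$, the ball
$B(a,T)$ contains $B(p,9d\rho)$. So if $a,b\in D$ have the same patch of radius
$T$, then $b-a$ is a short period on $B(p,9d\rho)$, and $b-a\in W$.

Let $E$ be a subspace of dimension 3 orthogonal to $W$. In $p+E$, take a cubic
grid of mesh $3r$ with a corner at $p$ and with $\lfloor\rho/(24r)\rfloor+1$ points
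on each side. It lies in $B(p,\rho/4)$. Choose a point of $\supp x$ within distance
$r$ of each point of the grid. The chosen points are in $D$ and have distinct
orthogonal projections on $E$. So they have distinct patches, and
$N_x(T)\geq(\rho/24r)^3$, as claimed.

Now let $d\geq4$ and suppose that $N_x(T)\leq CT^3$ for arbitrarily large $T$. The
cardinality of $D$ is at least a constant times $\rho^d$. So, for these values of
$T$, there is a set $D'\subset D$ of at least $c\rho^{d-3}$ points with the same
patch, where $c>0$ does not depend on $T$. It lies in a ball of radius $\rho$ of an
affine subspace of dimension $d-3\geq1$. For large $T$ it has at least two points.
Let $\eta\leq\rho$ be the least distance between two of them. Comparing volumes in
this subspace gives
\[
c\rho^{d-3}(\eta/2)^{d-3}\leq(2\rho)^{d-3},
\]
so $\eta$ is bounded independently of $T$. By FLC, one vector $v\neq0$ is then a
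period of $x$ on arbitrarily large balls. By (H1), some element of the hull has
period $v$. It is $r$-legal, a contradiction.
\end{proof}

For a tiling $x$ placed on $\Z^d$, we have $P_x(n)\geq N_x((n-1)/2)$. So
Theorem~\ref{thm:delone} and Lemma~\ref{lem:wang} give the lower bound in
Corollary~\ref{cor:exponent} for $d\geq3$.

\section{An aperiodic tile set of almost cubic complexity}\label{sec:example}

In this section we prove Theorem~\ref{thm:example}. We define a shift of finite
type $X$ by rules that can be checked on cubes of side 3. The tiles of $\T_d$ are
then the allowed patterns of side 3, each facet being colored by the two layers of
the pattern nearest to it. The shift $\Omega_{\T_d}$ is conjugate to $X$, and its
patterns of size $n$ correspond to the patterns of size $n+2$ of $X$. So it
suffices to prove the theorem for $X$.

\subsection{Robinson's tiles}

We recall the properties of Robinson's aperiodic set of Wang tiles that we need
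\cite[Sec.~2--3]{Rob71}, see also \cite{GJS12}.
\begin{enumerate}[(R1)]
\item Each tile is a \emph{cross} or an \emph{arm}, and is determined by its arrows
and by a parity marking. An arm is traversed by a \emph{principal arrow}, which may
be doubled by a \emph{side arrow}. Its other arrows come from its two neighbors in
the perpendicular direction.
\item For each $j\geq1$ there are four \emph{supertiles of order $j$}, of side
$2^j-1$, one for each orientation of the cross at their center. A supertile of
order $j+1$ consists of four supertiles of order $j$, a central cross, and four
half-lines of arms that separate the four supertiles. Along a half-line, the
principal and side arrows do not change. Every tiling contains supertiles of all
orders.
\item In a supertile of order $j+1$, the centers of the four supertiles of order
$j$ are the corners of a \emph{square of level $j$}, of side $2^j$, drawn by side
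arrows. The \emph{children} of a square of level $j\geq2$ are the four squares of
level $j-1$ centered at its corners. Two squares meet if and only if one is a child
of the other. The tile at a crossing shows which square is the parent, and at
which of its corners the child is centered.
\end{enumerate}
For the last assertion, the principal arrow at a crossing runs along the parent
and points away from the corner, and its side arrow is on the inner side of the
parent.

\subsection{The shift $X$}

For $a\geq0$, let $\delta_a(t)=\lfloor t/2^a\rfloor\bmod2$. This sequence has least
period $2^{a+1}$. For $u,w:\Z\to\{0,1\}$, write $u\to w$ if, for every $t\in\Z$,
\[
w(t+1)\neq w(t)\quad\Longleftrightarrow\quad(u(t),u(t+1))=(1,0).
\]
Then $\delta_a\to\delta_{a+1}$. If $u$ is a translate of $\delta_a$ and $u\to w$,
then $w$ is a translate of $\delta_{a+1}$. The \emph{alternating} sequences are the
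two translates of $\delta_0$.

Put $m=d-2$ and write the points of $\Z^d$ as $(z,t)\in\Z^2\times\Z^m$. A
configuration of $X$ consists of a Robinson tiling in the variable $z$, independent
of $t$, with decorations on the squares. Each piece of a square carries a
\emph{label} and two bits, which are copied along the square for each fixed $t$.
The label does not depend on $t$. It consists of an \emph{index}
$i\in\{1,\dots,m\}$, a \emph{type} 0 or 1, and a status which is \emph{active} or
\emph{passive}. On a passive square the bits are 0. On an active square of index
$i$ they depend only on $t_i$, so that the square carries a pair of sequences
$\Z\to\{0,1\}$. We impose three more rules.
\begin{enumerate}[(X1)]
\item The north-east child of a square of index $i$ is active and has index $i$.
The three other children are passive and have index $i+1$ modulo $m$.
\item On an active square of level 1, both sequences are alternating.
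\item Suppose that an active square carries $(w,w')$ and that its north-east child
carries $(u,u')$. If the parent has type 0, then $w=u$ and $u'\to w'$. If the
parent has type 1, then $u\to w$ and $w'$ is alternating.
\end{enumerate}
By (R3), the rules (X1) and (X3) can be checked at the crossings. A square of level
1 fits in a window of side 3. So $X$ is a shift of finite type of the announced
form.

\begin{lemma}\label{lem:aperiodic}
No configuration of $X$ has a nonzero period.
\end{lemma}

\begin{proof}
Let $(z,t)$ be a period. Then $z$ is a period of the Robinson tiling, so $z=0$. Fix
an index $i$ and an integer $k\geq1$. Start from a square of level $k+m$. By (X1),
after passing at most $m-1$ times to the south-west child, we reach a square of
index $i$ and of level greater than $k$. Its successive north-east descendants are
active, have index $i$, and include one square of each level $1,\dots,k$.

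By (X2) and (X3), each of these squares carries a translate of some $\delta_a$ and
a translate of some $\delta_b$. At level 1 we have $(a,b)=(0,0)$. From one level to
the next, $(a,b)$ becomes $(a,b+1)$ or $(a+1,0)$. So the $k$ pairs increase
lexicographically and are distinct. Since $k$ is arbitrary, $t_i$ is a period of
$\delta_c$ for arbitrarily large $c$. Hence $t_i=0$.
\end{proof}

\subsection{A configuration of low complexity}

Take a Robinson tiling which is an increasing union of supertiles, placed
alternately in the north-east and south-west corners of the next one. Every square
has a parent, and the squares form a tree. Choose the index of one square. Then
(X1) determines the index and the status of all of them. Let $(a_k,b_k)$,
$k\geq1$, be the sequence
\[
(0,0),\ (1,0),\ (1,1),\ (2,0),\ (2,1),\ (2,2),\ (3,0),\ \dots
\]
of the pairs with $0\leq b\leq a$ in lexicographic order. We have
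$b_k\leq a_k\leq\sqrt{2k}$. Give the squares of level $k$ the type 1 if $b_k=0$ and
the type 0 otherwise. On the active squares of level $k$, put the sequences
$(\delta_{a_k},\delta_{b_k})$. The rules (X2) and (X3) hold, so this defines a
configuration $x\in X$.

\begin{lemma}\label{lem:count}
There is a constant $C$ such that, for every $j\geq1$,
\[
P_x(2^j)\leq C\,8^j\,(j+4)^4\,2^{m\sqrt{2j}}.
\]
\end{lemma}

\begin{proof}
The plane is a grid of supertiles of order $j$, separated by single rows and
columns that repeat with period $2^j$. Consider a cubic window of side $2^j$. Its
projection on $\Z^2$ lies in a block $Q$ of side $2^{j+1}-1$, made of four of these
supertiles, of a central tile, and of the four half-lines that separate them. The
projection has at most $4^j$ positions in $Q$.

\emph{Tiles.} By (R2), each half-line of $Q$ consists of arms with the same
principal and side arrows, which can be read on the central tile. By (R1), the
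Robinson tiles of $Q$ are therefore determined by the central tile and by the
orientations of the four supertiles.

\emph{Labels.} Call a square \emph{high} if its level exceeds $j$, and \emph{low}
otherwise. High squares run along the separating lines and turn only at crosses.
So a high square that meets $Q$ passes through its central tile. By (R3), there are
at most two such squares, and if there are two, one is a child of the other. Each
of the four supertiles has its center on a square of level $j$. Every low square
that meets $Q$ is one of these squares or one of their descendants. By (X1), and
since the type depends only on the level, the labels of at most six squares
determine all the labels in $Q$. So the tiles and labels of $Q$ have a number of
possibilities which is bounded independently of $j$.

\emph{Bits of the low squares.} The sequences on an active square are determined by
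its level. For low squares, they all have period $2^{\lfloor\sqrt{2j}\rfloor+1}$.
So their bits in the window depend only on the residues of the last $m$ coordinates
of its corner modulo this number. This gives at most $2^{m(\sqrt{2j}+1)}$
possibilities.

\emph{Bits of the high squares.} If two active high squares meet $Q$, they have the
same index by (X1). So the high squares carry at most four sequences $\delta_c$,
all read on the same interval of $2^j$ values of one coordinate $t_i$. There are
$2^j$ positions for this interval modulo $2^j$. Fix one of them. If $c<j$, the
restriction of $\delta_c$ to the interval is determined by $c$. If $c\geq j$, then
$\delta_c$ can change only at the multiple of $2^j$ that lies in the interval, so
it has at most 4 possible restrictions. This gives at most $2^j(j+4)^4$
possibilities.

The lemma follows by multiplying these bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
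The shift $X$ contains $x$, and it has no periodic configuration by
Lemma~\ref{lem:aperiodic}. So $\T_d$ is aperiodic. The bound on the complexity
follows from Lemma~\ref{lem:count} with $j=\lceil\log_2(n+2)\rceil$.
\end{proof}

\section{Perspectives}

We have determined the least exponent, but we have not found the best constant in
Theorem~\ref{thm:main}. In the plane, every tiling by an aperiodic set satisfies
$P_x(m,n)>mn$ \cite{KM23}. Does every tiling by an aperiodic set of Wang cubes
satisfy $P_x(\ell,m,n)>\ell mn$? Our method needs periods that are much shorter
than the window, so it does not reach this threshold.

For $d\geq4$, Theorem~\ref{thm:delone} shows that $P_x(n)/n^3$ tends to infinity,
and Theorem~\ref{thm:example} shows that this ratio can stay below
$e^{C\sqrt{\log n}}$. We do not know how slowly it can grow.

Finally, Theorem~\ref{thm:example} bounds the complexity of one tiling and of its
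orbit closure. The shift $\Omega_{\T_d}$ is much larger, because the sequences on
different chains of active squares can be translated independently. The Wang shift
of \cite{Lab19} is minimal. Can a minimal aperiodic Wang shift of dimension
$d\geq4$ have complexity $o(n^d)$?

\end{document}
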